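\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Hl}{\{H_\lambda\}_{\lambda\in\Lambda}}
\newcommand{\N}{\mathfrak N}
\newcommand{\C}{\mathcal C}
\newcommand{\Lab}{\mathrm{Lab}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\he}{\hookrightarrow_h}

\begin{document}

\title{Sharp bounds for peripheral fillings of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a form of the group theoretic Dehn filling theorem with optimal constants. A length is assigned to peripheral elements by comparing distances between cosets. If the nontrivial elements of the filling kernels have length at least $8$, then the peripheral quotients embed in the filled group. This holds for arbitrary groups and subgroups. If the group is relatively hyperbolic and the lengths are at least $9$, then the filled group is relatively hyperbolic. Neither number can be decreased. The same argument extends the group theoretic part of the $6$--theorem of Agol and Lackenby to geometrically finite actions on CAT$(-1)$ spaces.
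\end{abstract}

\section{Introduction}

By Thurston's Dehn surgery theorem, a filling of a cusped hyperbolic $3$--manifold is hyperbolic as soon as finitely many slopes are avoided on each cusp. Agol \cite{Ago} and Lackenby \cite{Lac} found the optimal bound on the length of these slopes. If all filling slopes are longer than $6$ on the boundaries of disjoint cusp neighborhoods, then the filled manifold has word hyperbolic fundamental group, and $6$ cannot be decreased.

Thurston's theorem has an algebraic counterpart. Let $\Hl$ be a collection of subgroups of a group $G$ and let $\N=\{N_\lambda\}_{\lambda\in\Lambda}$, where $N_\lambda\lhd H_\lambda$. We write $N$ for the normal closure of $\bigcup N_\lambda$ in $G$ and put $G(\N)=G/N$. Suppose that $G$ is hyperbolic relative to $\Hl$. Osin \cite[Theorem 1.1]{Osi} proved that if the subgroups $N_\lambda$ avoid a certain finite set of nontrivial elements, then the groups $H_\lambda/N_\lambda$ embed in $G(\N)$, and $G(\N)$ is hyperbolic relative to them. Groves and Manning \cite{GM} obtained this independently for torsion free groups. Dahmani, Guirardel, and Osin \cite{DGO} extended the theorem to hyperbolically embedded subgroups, and the kernel $N$ was described in \cite{DGO,GMS,Sun}.

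In all these results the excluded set is governed by constants that are large or unspecified. Groves and Manning remark that control comparable to the $6$--theorem is not to be expected in the coarse setting \cite[Remark 1.4]{GM}. The theory of spinning families \cite{CMM,CM,ABMNR} gives bounds that are linear in the projection constant $\theta$; for instance, $1000\theta$ suffices for $N$ to be a free product \cite{BDDKPS}. Our aim is to give an exact bound.

Let $\C=\bigsqcup_\lambda G/H_\lambda$ be the set of all cosets. By a {\it gauge} we mean a $G$--invariant symmetric function $\rho\colon\C\times\C\to[0,\infty)$ that vanishes exactly on the diagonal and whose set of values is well--ordered. The triangle inequality is not required. For example, for $U\ne V$ one may take $\rho(U,V)=1+\dist(U,V)$, where $\dist$ is any word metric on $G$. A {\it step around} $Y\in\C$ is a pair $(U,V)$ of cosets different from $Y$ such that
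$$
\rho(U,V)\le\max\{\rho(Y,U),\rho(Y,V)\}.
$$
For $h\in H_\lambda$, let $\ell_\rho(h)\in\{0,1,\ldots,\infty\}$ be the least number of consecutive steps around the coset $H_\lambda$ that lead from some coset $U\neq H_\lambda$ to $hU$. Let $\ell_\rho(\N)$ be the infimum of $\ell_\rho(h)$ over all $\lambda$ and all $h\in N_\lambda\setminus\{1\}$.

\begin{thm}\label{main}
Let $G$ be any group, $\Hl$ any collection of subgroups, and $\rho$ any gauge.
\begin{enumerate}
\item[1)] If $\ell_\rho(\N)\ge8$, then $H_\lambda/N_\lambda\to G(\N)$ is injective for every $\lambda$.
\item[2)] If $\ell_\rho(\N)\ge9$ and $G$ is hyperbolic relative to $\Hl$, then $G(\N)$ is hyperbolic relative to $\{H_\lambda/N_\lambda\}_{\lambda\in\Lambda}$.
\item[3)] The first assertion is false with $7$ in place of $8$, and the second is false with $8$ in place of $9$. There are counterexamples in which $G$ is a free group of finite rank, hyperbolic relative to cyclic subgroups $H_\lambda$.
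\end{enumerate}
\end{thm}

No hyperbolicity is assumed in the first assertion, and neither bound depends on $G$ or on $\rho$.

In negative curvature the constant improves. Let $G$ act properly by isometries on a proper CAT$(-1)$ space. Assume that the action is {\it geometrically finite}: there is an invariant family of pairwise disjoint open horoballs, centered at the parabolic points, on whose complement $G$ acts cocompactly. Then $G$ is hyperbolic relative to the stabilizers $H_\lambda$ of representatives $Y_\lambda$ of the orbits of these horoballs (see \cite{Hru}), and $\C$ may be identified with the family. For distinct $Y,U,V\in\C$, put
\begin{equation}\label{horo}
\rho(U,V)=e^{\dist(U,V)/2},\qquad d_Y(U,V)=\frac{\rho(U,V)}{\rho(Y,U)\rho(Y,V)},
\end{equation}
and let $\rho(U,U)=d_Y(U,U)=0$. In real hyperbolic space, $d_Y(U,V)$ is the Euclidean distance between the projections of the centers of $U$ and $V$ to the horosphere $\partial Y$. The {\it horospherical length} of $h\in H_\lambda$ is $\inf_{U\ne Y_\lambda}d_{Y_\lambda}(U,hU)$.

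\begin{thm}\label{six}
In this setting, let $\ell$ be the infimum of the horospherical lengths of nontrivial elements of the subgroups $N_\lambda$. If $\ell\ge6$, then all maps $H_\lambda/N_\lambda\to G(\N)$ are injective. If $\ell>6$, then $G(\N)$ is hyperbolic relative to $\{H_\lambda/N_\lambda\}_{\lambda\in\Lambda}$. The latter can fail for $\ell=6$.
\end{thm}

For hyperbolic $3$--manifolds the sufficiency of these bounds is due to Agol and Lackenby. For hyperbolic manifolds of higher dimension with toral cusps, Fujiwara and Manning \cite{FM} work with the bound $2\pi$, under which they also construct nonpositively curved metrics on the fillings. Theorem \ref{six} applies in every dimension and to variable curvature $\le-1$.

To see that Theorem \ref{main} contains the theorem of \cite{Osi}, we use a particular gauge. Let $X$ be a generating set of $G$ relative to $\Hl$. The {\it coset graph} $K$ has vertex set $\C$, and distinct cosets $U,V$ are adjacent if $u^{-1}v\in X\cup\{1\}$ for some $u\in U$, $v\in V$. Hyperbolic embeddings and the metrics $\hat d_\lambda$ are recalled in Section 2.

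\begin{cor}\label{corhe}
Suppose that $\Hl\he(G,X)$. Let $\rho$ be the metric of $K$, and let $\delta\in\mathbb N$ be such that the triangles of $K$ are $\delta$--thin.
\begin{enumerate}
\item[1)] If $\ell_\rho(\N)\ge9$, then $\{H_\lambda/N_\lambda\}_{\lambda\in\Lambda}\he(G(\N),\bar X)$, where $\bar X$ is the image of $X$. Moreover, $N\cap X\subseteq N_\lambda$ for every $\lambda$.
\item[2)] We have $\ell_\rho(\N)\ge9$ whenever $\hat d_\lambda(1,h)>96\delta+19$ for all $\lambda$ and all $h\in N_\lambda\setminus\{1\}$.
\end{enumerate}
\end{cor}

If $G$ is hyperbolic relative to $\Hl$ and $X$ is finite, the second assertion excludes only finitely many elements \cite[Lemma 2.7]{Osi}. To make $G\to G(\N)$ injective on a finite set $S$, include $S^{-1}S$ in $X$ and exclude its nontrivial elements as well. This recovers all of \cite[Theorem 1.1]{Osi}.

We also obtain a presentation of the kernel. For $Y=gH_\lambda$, put $N_Y=gN_\lambda g^{-1}$.

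\begin{cor}\label{kernel}
Let $G$, $\Hl$, and $\rho$ be arbitrary, and let $\ell_\rho(\N)\ge8$. Then $N$ is the quotient of the free product $\ast_{Y\in\C}N_Y$ by the relations which identify $aba^{-1}$, for $a\in N_Y$ and $b\in N_Z$, with the corresponding element of $N_{aZ}$. In particular,
$$
N/[N,N]\cong\bigoplus_{\lambda\in\Lambda}\mathbb Z[G(\N)]\otimes_{\mathbb Z[H_\lambda/N_\lambda]}N_\lambda/[N_\lambda,N_\lambda].
$$
\end{cor}

For sufficiently deep fillings of hyperbolically embedded subgroups, this follows from the Cohen--Lyndon property established by Sun \cite{Sun}. We do not know whether that stronger property holds at our threshold. Also, the optimality in Theorem \ref{main} refers to the class of all gauges. Our examples use the gauge (\ref{horo}) in the hyperbolic plane, and we do not know the best constants for the metric of the coset graph.

The plan of the proof comes from \cite{Osi}: one cuts a minimal diagram with holes into a polygon and estimates the corners of the polygon. The surgeries in Step 2 of Lemma \ref{GB} are those of \cite{Osi}, and the final count is analogous to the Euler characteristic count in \cite{Ago,Lac}. The main new ingredient is a sharp inequality for polygons, Proposition \ref{poly}. It rests on a single axiom, which is an ordered form of the Behrstock inequality \cite{BBF}. Our short pairs are modeled on the relative neighborhood graph of \cite{Tou}.

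Section 2 collects the background. Polygons are studied in Section 3 and diagrams in Section 4. The results stated above are proved in Section 5.

\section{Preliminaries}

\noindent{\bf Conventions.} We assume that $\Lambda\ne\emptyset$. Cosets with different indices $\lambda$ are different elements of $\C$. For $g\in N$, let $q(g)$ be the least number of factors in an expression of $g$ as a product of elements of $\bigcup_{Y\in\C}N_Y$. The function $q$ is subadditive and invariant under conjugation. Bars denote images in $G(\N)$.

\medskip\noindent{\bf Relative Cayley graphs.} Let $X$ be a symmetric relative generating set, let $\mathcal H=\bigsqcup(H_\lambda\setminus\{1\})$, and let $\Gamma$ be the Cayley graph of $G$ over the alphabet $X\sqcup\mathcal H$. The corresponding word length is denoted by $|g|$. An edge of $\Gamma$ {\it belongs to} the coset $gH_\lambda$ if its endpoints lie in this coset and its label is a letter from $H_\lambda$. For $f,h\in H_\lambda$, let $\hat d_\lambda(f,h)\in[0,\infty]$ be the length of a shortest path from $f$ to $h$ none of whose edges belongs to $H_\lambda$. Following \cite{DGO}, we write $\Hl\he(G,X)$ if $\Gamma$ is hyperbolic and all balls of all the metrics $\hat d_\lambda$ are finite. The coset graph $K$ is quasi--isometric to $\Gamma$ via $g\mapsto gH_\lambda$, for any fixed $\lambda$.

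Relative hyperbolicity is understood as in \cite{Osi}: there is a finite relative presentation with a linear relative isoperimetric inequality.

\begin{lem}[{\cite[Proposition 4.28]{DGO}}]\label{rh}
Suppose that $X$ is finite. If $G$ is hyperbolic relative to $\Hl$, then $\Hl\he(G,X)$. The converse holds if $\Lambda$ is finite.
\end{lem}

The next lemma is a special case of \cite[Proposition 4.14]{DGO}, which generalizes \cite[Proposition 3.2]{Osi}. The value of $D$ will play no role in our bounds.

\begin{lem}\label{isol}
If $\Gamma$ is hyperbolic, there is a constant $D$ with the following property. Suppose that a side of a geodesic $n$--gon in $\Gamma$ is an edge labelled by $h\in H_\lambda$, and that no other edge of the polygon belongs to the same coset of $H_\lambda$. Then $\hat d_\lambda(1,h)\le Dn$.
\end{lem}

\noindent{\bf Hyperbolic spaces.} A geodesic triangle is {\it $\delta$--thin} if points with the same image in the comparison tripod are at distance at most $\delta$. If all triangles are $\delta$--thin, then each side of a geodesic $n$--gon lies within $\delta(\log_2n+1)$ of the union of the other sides. If a Cayley graph is hyperbolic and all words of length at most $n_0$ representing $1$ are taken as relators, then for large $n_0$ Dehn's algorithm bounds the area of each word representing $1$ by its length. In the other direction we need the following theorem of Gromov; see \cite{Bow} and \cite[Section III.H.2]{BH}.

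\begin{lem}\label{subq}
If a presentation, possibly with infinitely many generators, has relators of bounded length and Dehn function $o(n^2)$, then its Cayley graph is hyperbolic.
\end{lem}

\noindent{\bf Diagrams.} We do not need the cells of van Kampen diagrams, so we keep only their labels. A {\it diagram} is an oriented disc $\Delta$ with finitely many holes, a base point $o$ on the outer boundary, and a homomorphism $\Lab$ from the fundamental groupoid of $\Delta$ to $G$. Thus every path has a label in $G$, which depends only on its homotopy class. The label of $\Delta$ is the label of the outer boundary read from $o$. We use two standard facts.

(D1) An element $g$ is a product of $k$ conjugates of $\nu_1,\ldots,\nu_k$ if and only if it labels a diagram with $k$ holes labelled by $\nu_1,\ldots,\nu_k$. One of the factors may be taken to be the label of the loop that follows a prescribed simple arc from $o$ to a hole, goes around the hole, and returns.

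(D2) For any function $u\colon\Delta\to G$, we may replace the label of each path $p$ by $u(p_-)^{-1}\Lab(p)u(p_+)$. In this way a simple arc can be subdivided so that its pieces spell any word representing its label. Similarly, if a hole is labelled by an element of $N_\lambda$, we can arrange that all paths in its boundary have labels in $H_\lambda$. We then call it a hole of {\it type} $\lambda$.

\section{Angles and polygons}

\begin{defn}
An {\it angle structure} consists of a gauge $\rho$ and, for each $Y\in\C$, a pseudometric $d_Y$ on $\C\setminus\{Y\}$ with values in $[0,\infty]$. We require that $d_{gY}(gU,gV)=d_Y(U,V)$ for $g\in G$, and that
\begin{equation}\label{A}
d_Y(U,V)>1\quad\Longrightarrow\quad\rho(U,V)>\max\{\rho(Y,U),\rho(Y,V)\}.
\end{equation}
The structure is {\it multiplicative} if all $d_Y$ are finite and $d_Y(U,V)\,d_U(Y,V)\le1$ for distinct $Y,U,V$. We put $\kappa=3$ for multiplicative structures and $\kappa=4$ otherwise. Finally, let
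$$
\ell(\N)=\inf\{d_Y(U,\nu U)\;:\;Y,U\in\C,\ U\ne Y,\ \nu\in N_Y\setminus\{1\}\}.
$$
\end{defn}

Every gauge $\rho$ gives an angle structure in which $d_Y(U,V)$ is the least number of steps around $Y$ leading from $U$ to $V$. For this structure $\ell(\N)=\ell_\rho(\N)$. Horoballs provide a second example.

\begin{lem}\label{horolem}
The formulas (\ref{horo}) define a multiplicative angle structure.
\end{lem}

\begin{proof}
The horoballs are disjoint and the space is proper, so only finitely many of them meet a given ball. By cocompactness, there are finitely many orbits of pairs of horoballs at distance at most $R$, for each $R$. Hence $\rho$ is a gauge. Since $\rho\ge1$ off the diagonal, (\ref{A}) holds, and $d_Y(U,V)\,d_U(Y,V)=\rho(Y,U)^{-2}\le1$.

It remains to check the triangle inequality. Let $\beta_U$ be the Busemann function that vanishes on $\partial U$ and is negative in $U$. The Gromov product at a point $z$ of the centers $\xi,\eta$ of $U,V$ is
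$$
(\xi|\eta)_z=\tfrac12\big(\beta_U(z)+\beta_V(z)-\dist(U,V)\big),
$$
and $e^{-(\xi|\eta)_z}$ is a metric on the boundary by Bourdon's theorem \cite{Bou}. Let $z_t$ tend to the center of $Y$ along a ray, with $\beta_Y(z_t)=-t$. Then $\beta_U(z_t)=t+\dist(Y,U)+o(1)$. So $d_Y$ is the limit of the metrics $e^{t-(\xi|\eta)_{z_t}}$.
\end{proof}

Fix an angle structure. A coset $Y\notin\{U,V\}$ {\it blocks} the pair $(U,V)$ if $d_Y(U,V)>1$. A pair is {\it short} if no coset blocks it. A {\it chain of length $m$} is a sequence $V_0,\ldots,V_m$ in which consecutive terms form short pairs. Any two cosets are joined by a chain. This follows by induction on $\rho$, because a pair that is not short can be split at a blocking coset into two pairs with smaller values of $\rho$.

A {\it polygon} is a cycle with $n\ge2$ vertices, each carrying a coset. Different vertices may carry the same coset, and we denote a vertex and its coset by the same letter. The {\it angle} at a vertex $Y$ with neighbors $Y^-,Y^+$ is $d_Y(Y^-,Y^+)$.

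\begin{prop}\label{poly}
Suppose that some vertices of an $n$--gon are marked so that
\begin{enumerate}
\item[a)] the coset of a marked vertex is not carried by any other vertex;
\item[b)] no marked vertex blocks a side.
\end{enumerate}
Then the sum of the angles at the marked vertices is at most $\kappa(n-2)$.
\end{prop}

\begin{proof}
We use induction on $n$. If $n=2$ the marked angles vanish, and if $n=3$ each of them is at most $1$ by b). Let $n\ge4$.

We say that a marked vertex $Y$ {\it separates} two other vertices $U,V$ if $d_Y(U,V)>2$. In this case every vertex $Z$ satisfies
\begin{equation}\label{conv}
\rho(Y,Z)<\max\{\rho(U,Z),\rho(V,Z)\}.
\end{equation}
This is clear for $Z=Y$. Otherwise $d_Y(U,Z)>1$ or $d_Y(V,Z)>1$, and (\ref{A}) applies.

Call a diagonal {\it free} if no marked vertex separates its ends. Free diagonals exist. Indeed, by b) the diagonal $Y^-Y^+$ can be separated only by $Y$, so it is free if $Y$ is unmarked. If all vertices are marked, choose $Y,Z$ with $\rho(Y,Z)$ maximal. Then $d_Y(Y^\pm,Z)\le1$ by (\ref{A}), and again $Y^-Y^+$ is free.

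Let $PQ$ be a free diagonal with $r=\rho(P,Q)$ minimal. It divides the polygon into an $n_1$--gon and an $n_2$--gon, where $(n_1-2)+(n_2-2)=n-2$. By the triangle inequality at $P$ and $Q$, it is enough to prove the required bound for each of them. Let
$$
P=Y_0,\ Y_1,\ \ldots,\ Y_j,\ Y_{j+1}=Q
$$
be one of the two. We must show that its marked angles sum to at most $\kappa j$. If no marked $Y_i$ blocks $(P,Q)$, this is the inductive assumption. So we may assume, by (\ref{A}), that some $Y_i$ lies in the set
$$
L=\{Y\text{ marked}\;:\;\rho(P,Y)<r,\ \rho(Y,Q)<r\}.
$$

{\it Claim. If $Y_i\in L$, then every $Y_l$ with $0<l<i$ lies in $L$ and satisfies $\rho(P,Y_l)<\rho(P,Y_i)$.}

Start with the sequence $(P,Y_i)$. As long as two consecutive terms $U,V$ are not adjacent in the original polygon, insert between them a marked vertex that separates them. Such a vertex exists by the choice of $r$, since $\rho(U,V)<r$. By (\ref{A}) the two new pairs have smaller values of $\rho$ than $(U,V)$, so this inequality persists and the process stops. Applying (\ref{conv}) with $Z=P$ and $Z=Q$, we see inductively that each inserted vertex $Y$ satisfies
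$$
\rho(P,Y)<\rho(P,Y_i)\quad\text{and}\quad\rho(Y,Q)<r.
$$
In particular $Y\in L$, so $Y\neq Q$. The final sequence is a walk along the sides from $P$ to $Y_i$ that avoids $Q$. It must visit $Y_1,\ldots,Y_{i-1}$, and the claim follows.

The claim also holds with $P$ and $Q$ interchanged. Therefore all of $Y_1,\ldots,Y_j$ lie in $L$. Applying the claim to each of them, we find that $\rho(P,Y_i)$ strictly increases and $\rho(Y_i,Q)$ strictly decreases for $0\le i\le j+1$. By (\ref{A}), the numbers
$$
a_i=d_{Y_i}(P,Y_{i-1})\quad(1\le i\le j+1),\qquad b_i=d_{Y_i}(Y_{i+1},Q)\quad(0\le i\le j)
$$
are at most $1$. Note that $a_1=b_j=0$, and that $a_{j+1}$ and $b_0$ are the angles at $Q$ and $P$.

For $1\le i\le j$, let $\alpha_i$ be the angle at $Y_i$ and put $t_i=\alpha_i-a_i-b_i$. As $PQ$ is free, $t_i\le d_{Y_i}(P,Q)\le2$. We assert that
\begin{equation}\label{local}
t_i+a_{i+1}+b_{i-1}\le\kappa .
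\end{equation}
This is obvious if $\kappa=4$ or $t_i\le1$. Suppose that the structure is multiplicative and $1<t_i\le2$. Since $d_{Y_i}(P,Y_{i+1})\ge\alpha_i-a_i\ge t_i$, we have $a_{i+1}\le1/t_i$. Similarly $b_{i-1}\le1/t_i$. Now (\ref{local}) follows from the inequality $t+2/t\le3$ for $t\in[1,2]$.

Summing (\ref{local}) over $i$ gives $\alpha_1+\cdots+\alpha_j+a_{j+1}+b_0\le\kappa j$.
\end{proof}

\section{Diagram surgery}

We keep an angle structure fixed and write $\ell=\ell(\N)$. A coset $Y$ is called a {\it center} of $g\in N$ if $q(\nu g)<q(g)$ for some $\nu\in N_Y$. The two assertions of the next lemma are proved by a common induction.

\begin{lem}\label{GB}
Suppose that $\ell\ge2\kappa$, and let $k\ge1$.
\begin{enumerate}
\item[1)] Let $g\in N$ and $q(g)=k$. If a chain $V_0,\ldots,V_m$ with $m\ge0$ and $V_m=gV_0$ contains no center of $g$, then
$$
\ell k\le\kappa(2k+m-2).
$$
\item[2)] If $g\in N$ fixes $Y\in\C$ and $q(g)\le k$, then $g\in N_Y$.
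\end{enumerate}
\end{lem}

\begin{proof}
The second assertion follows from the first one for $1,\ldots,k$. Indeed, choose $\nu\in N_Y$ so that $k'=q(\nu g)\le k$ is minimal. Then $Y$ is not a center of $\nu g$. If $k'\ge1$, the chain of length $0$ at $Y$ gives $\ell k'\le\kappa(2k'-2)$, which is impossible. So $\nu g=1$.

We now prove 1), assuming 2) for elements with $q<k$. Take a diagram $\Delta$ labelled by $g$ with $k$ holes, each of some type $\lambda$. Since $k=q(g)$, the labels of the holes are nontrivial. Put $C_x=H_\lambda\in\C$ for a point $x$ on a hole of type $\lambda$, and put $C_o=V_0$.

Observe that if a simple arc $a$ goes from $o$ to a point $x$ of a hole, then $Y=\Lab(a)C_x$ is a center of $g$. Indeed, (D1) gives $g=g_1\nu g_2$ with $\nu\in N_Y$ and $q(g_1)+q(g_2)<k$. Thus $\nu^{-1}g=(\nu^{-1}g_1\nu)g_2$ has $q<k$.

\medskip\noindent{\bf Step 1: the polygon.} A {\it cut system} is a set of $k$ simple arcs, disjoint except possibly at $o$, that form a tree whose vertices are $o$ and the holes. The {\it weight} of an arc $a$ from $x$ to $y$ is $\rho(C_x,\Lab(a)C_y)$. Sums of $k$ values of $\rho$ form a well--ordered set, so there is a cut system of minimal total weight.

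Cutting along it gives a disc $\widetilde\Delta$. Its boundary consists of the outer boundary of $\Delta$ and $2k$ copies of the cuts. These copies join consecutive {\it corners} $z_0,\ldots,z_{2k}$. Each corner is a copy of $o$ or a subarc of a hole, and $z_0,z_{2k}$ are the two ends of the outer boundary. Choose a point $x$ in the corner $z_i$ and a path $p$ in $\widetilde\Delta$ from $z_0$ to $x$, and set $Z_i=\Lab(p)C_x$. This coset does not depend on the choices. An arc in $\widetilde\Delta$ from $z_i$ to $z_j$ has weight $\rho(Z_i,Z_j)$.

We have $Z_0=V_0$ and $Z_{2k}=V_m$. Together with the chain, the sequence $Z_0,\ldots,Z_{2k}$ therefore forms a polygon with $2k+m$ vertices. Mark the vertices whose corners lie on holes. By the observation above, they are centers of $g$.

\medskip\noindent{\bf Step 2: condition a).} A marked vertex differs from every $V_i$, since the chain contains no centers. Suppose that $Z_j$ is marked and $Z_i=Z_j$ for some $i\ne j$. Let $a$ be a simple arc through the interior of $\widetilde\Delta$ from $z_i$ to $z_j$, and let $\lambda$ be the type of the hole containing $z_j$.

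If $z_i$ is a copy of $o$, then $V_0=\Lab(a)H_\lambda$ is a center, which is excluded. Otherwise $z_i$ also lies on a hole of type $\lambda$, and $\Lab(a)\in H_\lambda$. If the two holes are different, cutting along $a$ merges them into one. Its label lies in $N_\lambda$, because $N_\lambda\lhd H_\lambda$. This contradicts $q(g)=k$.

Suppose that both corners lie on the same hole $c$. Then $a$ and a subarc of $c$ bound a part $\Xi$ of $\Delta$ that does not contain $o$. As the corners are different, some cut enters $\Xi$ from $c$. This cut does not cross $a$, so it ends at another hole, which lies in $\Xi$. Thus $\Xi$ has at least one and at most $k-1$ holes. Its outer label lies in $H_\lambda\cap N$, and hence in $N_\lambda$ by the inductive assumption. Deleting $\Xi$ replaces $c$ and the holes of $\Xi$ by a single hole labelled by an element of $N_\lambda$. This is again a contradiction.

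\medskip\noindent{\bf Step 3: condition b).} The sides coming from the chain are short. Suppose that a marked vertex $Z_j$ blocks the side $(Z_{i-1},Z_i)$, which is a copy of a cut $t$. By (\ref{A}), the arcs in $\widetilde\Delta$ from $z_j$ to $z_{i-1}$ and from $z_j$ to $z_i$ both have smaller weight than $t$. Removing $t$ divides the tree into two components, and one of these two arcs reconnects them. We get a cut system of smaller weight, which is impossible.

\medskip\noindent{\bf Step 4: counting angles.} Let $c$ be a hole of type $\lambda$, labelled by $\nu\ne1$ when read from a point $x$. Let $t_1,\ldots,t_e$ be the cuts leaving $c$, in cyclic order from $x$. Let $p_i$ be the path that runs from $x$ along $c$ to $t_i$ and then along $t_i$ to its end $y_i$. Put $U_i=\Lab(p_i)C_{y_i}$ and $U_{e+1}=\nu U_1$. Up to translation by elements of $G$, the corners on $c$ together with their neighbors in the polygon are the triples $(U_i,H_\lambda,U_{i+1})$, $1\le i\le e$. Their angles sum to at least $d_{H_\lambda}(U_1,\nu U_1)\ge\ell$.

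The sum of all marked angles is therefore at least $\ell k$. By Proposition \ref{poly} it is at most $\kappa(2k+m-2)$.
\end{proof}

\begin{prop}\label{count}
Let $g\in N$ and $Y\in\C$.
\begin{enumerate}
\item[1)] If $\ell\ge2\kappa$ and the pair $(Y,gY)$ is short, then $g\in N_Y$. In particular, $N\cap H_\lambda=N_\lambda$ for all $\lambda$.
\item[2)] If $\ell>2\kappa$ and a chain of length $m$ joins $Y$ to $gY$, then
$$
q(g)\le m+1+\frac{\kappa m}{\ell-2\kappa}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $V_0=Y,\ldots,V_m=gY$ be a chain. Choose $\nu_i\in N_{V_i}$ so that $g'=\nu_0\nu_1\cdots\nu_mg$ has the least possible value $k=q(g')$. Put $V_i'=\nu_0\cdots\nu_iV_i$. Then $(V_i',V_{i+1}')$ is a translate of $(V_i,V_{i+1})$, so the cosets $V_i'$ form a chain from $Y$ to $g'Y$. Multiplying $g'$ on the left by an element of $N_{V_i'}$ amounts to changing $\nu_i$. Hence this chain contains no center of $g'$. By Lemma \ref{GB}, either $k=0$ or
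$$
(\ell-2\kappa)k\le\kappa(m-2).
$$
Since $q(g)\le k+m+1$, the second assertion follows.

For the first assertion take $m=1$. Then $k=0$, so $g=\nu_1^{-1}\nu_0^{-1}$ and $gY=\nu_1^{-1}Y$. As $\nu_1$ fixes $gY$, we get $gY=Y$. Thus $\nu_0,\nu_1\in N_Y$ and $g\in N_Y$.
\end{proof}

Near the threshold, Proposition \ref{count} is all the control we have over diagrams. The next two results show that a linear bound on $q$ is enough. The use of thin polygons in the first one is in the spirit of Olshanskii \cite{Ols}.

\begin{prop}\label{hyp}
Suppose that $\Gamma$ is hyperbolic and that $q(g)\le C|g|$ for some constant $C$ and all $g\in N$. Then the Cayley graph of $G(\N)$ over $X\sqcup\mathcal H$ is hyperbolic.
\end{prop}

\begin{proof}
Take as relators all words of length at most $n_0$ that represent elements of $N$, where $n_0$ is large in terms of $C$ and the constant $\delta$ of $\Gamma$. We show by induction on $n$ that every word $W$ of length $n$ representing an element of $N$ has area at most $n^{3/2}$. Lemma \ref{subq} then completes the proof. We may assume that $n>n_0$. Put $s=\lceil n^{1/4}\rceil$.

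Consider the diagrams $\Delta$ with the following properties. The outer boundary is subdivided into arcs that spell $W$. There are $k\le Cn$ holes. Each hole is labelled by an element of $N$ and is subdivided into at most $2s$ arcs with labels of length at most $1$. Such diagrams exist by the assumption on $q$.

Let $T$ be a finite graph embedded in $\Delta$ such that $T\cup\partial\Delta$ is connected and $T$ meets $\partial\Delta$ only in subdivision points that are vertices of $T$. The {\it length} of an edge $t$ is $|\Lab(t)|$. Choose the pair $(\Delta,T)$ so that the total length of $T$ is minimal and, subject to this, $T$ has as few edges as possible. After contracting each boundary component to a point, $T$ becomes a tree in which all other vertices have degree at least $3$. So $T$ has at most $2k$ edges.

By (D2) we may subdivide each edge of $T$ so that it spells a geodesic word. Cutting along $T$ gives a disc $\widetilde\Delta$. Its boundary defines a geodesic polygon in $\Gamma$ with at most $n+(2s+4)k\le n^2$ sides. Since $\delta(2\log_2n+1)+1\le s$, every vertex of $\Gamma$ on one side is within distance $s$ of a vertex of $\Gamma$ on another side.

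We claim that every edge $t$ of $T$ has length at most $2s+1$. Otherwise $t$ has a subdivision point $x$ at distance more than $s$ from both ends. Fix a copy of $x$ in $\widetilde\Delta$. There is an arc $b$ through the interior of $\widetilde\Delta$ from this copy to a subdivision point $y$ on another side, with $|\Lab(b)|\le s$. There are two cases.

First suppose that $y$ is not a point of $t$ within distance $s$ of $x$ along $t$. Then the path from $x$ to $y$ in the contracted tree begins with a subarc of $t$ of length more than $s$. Replacing this subarc with $b$ preserves connectedness and shortens $T$, a contradiction.

In the remaining case, $b$ leaves $t$ on one side and returns to it on the other. Together with the subarc of $t$ between $x$ and $y$, it forms a simple closed curve $\gamma$. By (D2), $\gamma$ can be subdivided into at most $2s$ arcs with labels of length at most $1$. Its label lies in $N$ by (D1). Exactly one end of $t$ lies inside $\gamma$. The part of the tree beyond this end contains a leaf, so $\gamma$ surrounds at least one hole. Delete everything inside $\gamma$ and regard $\gamma$ as a hole. The number of holes does not increase, and what remains of $T$ still connects the boundary and is shorter. This contradiction proves the claim.

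The boundary of $\widetilde\Delta$ now spells a word of length at most
$$
n+2sk+4k(2s+1)\le(1+14C)ns.
$$
This word is trivial in $G$, so its area is at most its length. By induction, each hole has area at most $(2s)^{3/2}$. Hence the area of $W$ is at most $(1+14C)ns+Cn(2s)^{3/2}$. This is $O(n^{11/8})$, and so it is at most $n^{3/2}$ when $n_0$ is large enough.
\end{proof}

\begin{prop}\label{proper}
Suppose that $\Hl\he(G,X)$, that $N\cap H_\lambda=N_\lambda$ for all $\lambda$, and that $q(g)\le C|g|$ for all $g\in N$. Then $\{H_\lambda/N_\lambda\}_{\lambda\in\Lambda}\he(G(\N),\bar X)$.
\end{prop}

\begin{proof}
By Proposition \ref{hyp}, it remains to show that $\hat d_\lambda$--balls in $\bar H_\lambda$ are finite. Suppose that $\hat d_\lambda(1,\bar h)\le R$ in the quotient, where $h\in H_\lambda$. Lift a path realizing this distance to a path in $\Gamma$ that starts at $1$, and let $W$ be its label. Consider all equalities in $G$ of the form
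\begin{equation}\label{expr}
W=h_0z_1h_1\cdots z_kh_k,\qquad z_j=t_j\nu_jt_j^{-1},
\end{equation}
where $h_i\in H_\lambda$, $\nu_j\in N_{\lambda_j}\setminus\{1\}$, and the $t_j$ are geodesic words. Since $Wh^{-1}\in N$, there is one with $k\le C(R+1)$. Choose one with $k$ minimal and, subject to this, with $\sum|t_j|$ minimal.

The equality (\ref{expr}) defines a geodesic polygon with at most $4k+1+R$ sides, namely the $h_i$, $t_j^{\pm1}$, $\nu_j$, and the letters of $W$. Suppose that $h_i\ne1$. The side $h_i$ belongs to the coset $Y=h_0z_1\cdots z_iH_\lambda$. We show that no other edge belongs to $Y$.

The image of $Y$ is $\bar H_\lambda$, so no edge of $W$ belongs to $Y$. If a side $h_j$ with $j\ne i$ did, the factors from $h_i$ to $h_j$ could be merged into one element of $H_\lambda$, reducing $k$.

Now consider the edges of $z_j$. We may assume that $j>i$, the other case being symmetric. Let $u$ be the product of the factors strictly between $h_i$ and $z_j$. If the edge $\nu_j$ belongs to $Y$, then $uz_ju^{-1}\in H_\lambda$. Writing $uz_j=(uz_ju^{-1})u$ then reduces $k$. If an edge of $t_j$ or $t_j^{-1}$ belongs to $Y$, then $t_j=t't''$, where $t'$ is nonempty and $f=uz_j^{\epsilon}t'\in H_\lambda$ for some $\epsilon\in\{0,1\}$. In this case
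$$
uz_j=f\,(t''\nu_jt''^{-1})\,f^{-1}u .
$$
Substituting this in (\ref{expr}) keeps $k$ and reduces $\sum|t_j|$. Both possibilities contradict minimality.

By Lemma \ref{isol}, $\hat d_\lambda(1,h_i)\le D(4k+1+R)$ for all $i$. Thus $\bar h=\bar h_0\cdots\bar h_k$ is a product of boundedly many elements of a finite set that depends only on $R$ and $\lambda$.
\end{proof}

\section{Proofs of the main results}

The positive assertions of Theorems \ref{main} and \ref{six} are special cases of the following result. For the former we use the angle structure defined by steps, with $\kappa\le4$. For the latter we use Lemma \ref{horolem}, with $\kappa=3$.

\begin{thm}\label{general}
Fix an angle structure. If $\ell(\N)\ge2\kappa$, then all maps $H_\lambda/N_\lambda\to G(\N)$ are injective. If $\ell(\N)>2\kappa$ and $G$ is hyperbolic relative to $\Hl$, then $G(\N)$ is hyperbolic relative to $\{H_\lambda/N_\lambda\}_{\lambda\in\Lambda}$.
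\end{thm}

\begin{proof}
The first assertion is contained in Proposition \ref{count}.

For the second, let $X$ be a finite relative generating set and suppose first that $\Lambda$ is finite. Fix $B\in\{H_\lambda\}\subseteq\C$. Choose a chain from $B$ to each of the finitely many cosets $xB$, $x\in X$, and $H_\lambda$, $\lambda\in\Lambda$. For $h\in H_\lambda$, the chain from $B$ to $H_\lambda$ and its $h$--translate together join $B$ to $hB$. Hence there is a constant $c$ such that $B$ is joined to $gB$ by a chain of length at most $c|g|$, for every $g\in G$. By Proposition \ref{count}, $q(g)\le C|g|$ on $N$ for some $C$. Now apply Proposition \ref{proper} and Lemma \ref{rh}.

In general, the relators of a finite relative presentation involve only a finite set of indices $\Lambda_0$, which we may take to be nonempty. Then $G=G_0\ast(\ast_{\lambda\notin\Lambda_0}H_\lambda)$, where $G_0$ is hyperbolic relative to $\{H_\lambda\}_{\lambda\in\Lambda_0}$. Restricting the angle structure to $\bigsqcup_{\lambda\in\Lambda_0}G_0/H_\lambda$ does not decrease $\ell$. So the filling of $G_0$ is relatively hyperbolic. The group $G(\N)$ is the free product of this filling and the remaining groups $H_\lambda/N_\lambda$, and the assertion follows.
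\end{proof}

\begin{proof}[Proof of the optimality assertions]
Take a decomposition of a closed oriented surface into triangles and squares, and remove the vertices. Realize each face as a regular ideal polygon in $\mathbb H^2$, with congruent horoballs at its vertices that touch at the midpoints of the sides. Glue the faces midpoint to midpoint. The result is a complete hyperbolic surface of finite area with disjoint open cusp neighborhoods. Its fundamental group $G$ is free and is hyperbolic relative to the cyclic cusp subgroups $H_\lambda$. Let $\rho$ and $d_Y$ be given by (\ref{horo}).

The values of $\rho$ are Penner's $\lambda$--lengths, and they satisfy the Ptolemy relation \cite{Pen}. Thus $\rho=1$ on the edges of the tiling of $\mathbb H^2$, and $\rho=\sqrt2$ on the diagonals of its squares. If $Y$ and $U$ are not vertices of a common tile, they are separated by an edge $PQ$, and
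$$
\rho(Y,U)=\rho(Y,P)\rho(Q,U)+\rho(Y,Q)\rho(P,U)\ge2 .
$$
So $\rho(Y,U)\ge\sqrt2$ unless $U$ is a neighbor of $Y$ in the tiling.

Project all cosets to the horocycle $\partial Y$. Consecutive neighbors of $Y$ project to points at distance $1$ across a triangle and $\sqrt2$ across a square. A step $(U,V)$ around $Y$ satisfies
$$
d_Y(U,V)\le1/\min\{\rho(Y,U),\rho(Y,V)\}.
$$
It therefore moves the projection by at most $1$, and by at most $1/\sqrt2$ unless $U$ or $V$ is a neighbor of $Y$.

Suppose that $r$ steps lead from one neighbor to another without visiting a neighbor in between, and that these two neighbors are separated by $a$ triangles and $b$ squares at $Y$. Then $r\ge a+2b$. For $r=1$ this follows from $a+\sqrt2\,b\le1$. For $r\ge2$ we have $a+\sqrt2\,b\le2+(r-2)/\sqrt2$, whence $a+2b\le r+2\sqrt2-2<r+1$.

Now let $h$ fix $Y$ and translate $\partial Y$ across $a$ triangles and $b$ squares. Consider a sequence of steps from $U$ to $hU$. If it visits no neighbor of $Y$, it has at least $\sqrt2(a+\sqrt2\,b)\ge a+2b$ steps. Otherwise we shift it cyclically so that it starts at a neighbor, split it at the neighbors, and apply the previous paragraph. In both cases
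\begin{equation}\label{lower}
\ell_\rho(h)\ge a+2b .
\end{equation}

Take first the sphere, decomposed as the rhombicuboctahedron. Each of its $24$ vertices is surrounded by one triangle and three squares. Put $N_\lambda=H_\lambda$ for $23$ of the cusps and $N_\lambda=\{1\}$ for the last one. Then $\ell_\rho(\N)\ge7$ by (\ref{lower}). However, $G(\N)$ is trivial, so the last cusp subgroup does not embed.

Next take the torus made of one square, and put $N_1=H_1$. There are four corners at the puncture, so $\ell_\rho(\N)\ge8$. But $G(\N)\cong\mathbb Z^2$ is not hyperbolic relative to the trivial subgroup.

Finally, the torus made of two triangles has a cusp of length $6$, and filling it again gives $\mathbb Z^2$. This completes the proofs of Theorems \ref{main} and \ref{six}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhe}]
1) Use the angle structure defined by steps. By (\ref{A}), equal or adjacent vertices of $K$ form a short pair. Hence $H_\lambda$ is joined to $gH_\lambda$ by a chain of length at most $2|g|$, and $(H_\lambda,xH_\lambda)$ is short for $x\in X$. The assertion follows from Propositions \ref{count} and \ref{proper}.

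2) Let $(U,V)$ be a step around $Y$. Choose any geodesics $[Y,U]$ and $[Y,V]$ in $K$, and let $U',V'$ be the vertices following $Y$ on them. We first show that $U'$ and $V'$ are joined in $K\setminus\{Y\}$ by a path of length at most $6\delta+1$.

A geodesic $[U,V]$ misses $Y$, since $\rho(U,V)<\rho(U,Y)+\rho(Y,V)$. In particular, the Gromov product $p=(U|V)_Y$ is at least $1/2$. Let $U''\in[Y,U]$ be the vertex at distance $\min\{\delta+1,\rho(Y,U)\}$ from $Y$, and define $V''$ in the same way. If $p\ge\delta+1$, then $\rho(U'',V'')\le\delta$. Otherwise $U''$ is within $\delta$ of the vertex of $[U,V]$ at the same distance from $U$, and similarly for $V''$. These two vertices of $[U,V]$ are at distance at most $2\delta+2-2p\le2\delta+1$. Each connecting geodesic of length at most $\delta$ either is trivial or starts at distance $\delta+1$ from $Y$, so it misses $Y$. Adding the segments $[U',U'']$ and $[V'',V']$, each of length at most $\delta$, gives the required path.

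Now let $Y=H_\lambda$, $h\in H_\lambda$, and $\ell_\rho(h)\le8$. Repeating a term if necessary, we have eight steps $U_0,\ldots,U_8=hU_0$. Choose geodesics $[Y,U_i]$ so that $[Y,U_8]=h[Y,U_0]$. We obtain a path in $K\setminus\{Y\}$ of length $j\le48\delta+8$ from a neighbor $U'$ of $Y$ to $hU'$. Pick $f\in H_\lambda$ and $x\in X\cup\{1\}$ with $fx\in U'$. Using at most one edge of $\Gamma$ inside each coset on this path and at most one edge between consecutive cosets, we join $fx$ to $hfx$. This gives a path in $\Gamma$ from $f$ to $hf$ of length at most $2j+3$, none of whose edges belongs to $H_\lambda$. Thus $\hat d_\lambda(1,f^{-1}hf)\le96\delta+19$. Since $N_\lambda\lhd H_\lambda$, such an element $h$ cannot lie in $N_\lambda\setminus\{1\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kernel}]
Let $\widetilde N$ be the group given by the stated presentation, and let $\partial\colon\widetilde N\to N$ be the natural epimorphism. Each $N_Y$ embeds in $\widetilde N$; call its image $\widetilde N_Y$. The group $G$ acts on $\widetilde N$ by permuting these subgroups. By the defining relations, conjugation by $u\in\widetilde N$ coincides with the action of $\partial u$.

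Let $\widetilde G=\widetilde N\rtimes G$. The map $\pi(u,g)=(\partial u)g$ is an epimorphism onto $G$, and conjugation by $w\in\widetilde G$ acts on $\widetilde N$ as $\pi(w)$ does. The cosets of the subgroups $\widetilde H_\lambda=\pi^{-1}(H_\lambda)$ are identified with $\C$, so $\rho$ is a gauge for them. The subgroup $\widetilde N_{H_\lambda}$ is normal in $\widetilde H_\lambda$, and its nontrivial elements have the same lengths as those of $N_\lambda$. The normal closure of all these subgroups is $\widetilde N$. The first assertion of Theorem \ref{main}, which applies to arbitrary groups, now gives
$$
\ker\partial\subseteq\widetilde N\cap\widetilde H_\lambda=\widetilde N_{H_\lambda}.
$$
Since $\partial$ is injective on $\widetilde N_{H_\lambda}$, it is an isomorphism. Abelianizing the presentation shows that $N/[N,N]$ is the module of $N$--coinvariants of $\bigoplus_{Y\in\C}N_Y/[N_Y,N_Y]$, which is the stated direct sum.
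\end{proof}

\end{document}
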